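\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\plog}{\mathrm{polylog}}
\newcommand{\Out}{\mathrm{out}}
\newcommand{\In}{\mathrm{in}}

\title{Fault-Tolerant Connectivity Labels of $\log n\cdot(\log\log n)^{O(1)}$ Bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A fault-tolerant connectivity labeling lets one decide whether two vertices $s$ and $t$ stay connected after a set $F$ of edges fails, by reading only the labels of $s$, $t$ and $F$. We prove that every $n$-vertex graph has labels of $O(\log n\,(\log\log n)^9)$ bits from which a deterministic decoder answers \emph{all} queries, with \emph{any} number of faults, in $\tilde O(|F|)$ time. The label size is optimal up to the $(\log\log n)^9$ factor. The best previous size for unrestricted faults was $O(\log^2n)$, even among randomized schemes that may err on some queries. Our labels are computed by a randomized polynomial-time algorithm. We also reduce the query time of the deterministically constructed $O(\log^2n)$-bit labels from $O(|F|^3\log n)$ to $\tilde O(|F|)$.
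\end{abstract}

\section{Introduction}

\subsection{Motivation and Background}

An \emph{$f$-fault-tolerant connectivity ($f$-FTC) labeling scheme} gives each vertex and edge of a graph $G$ a binary label. A query $(s,t,F)$ consists of two vertices and at most $f$ edges. From their labels alone, a decoder must tell whether $s$ and $t$ are connected in $G-F$. The labels have \emph{full query support} if all queries are answered correctly. They have \emph{whp query support} if each fixed query is answered correctly with high probability.

Dory and Parter~\cite{DP21} gave the first schemes for general graphs, all randomized. Izumi, Emek, Wadayama and Masuzawa~\cite{IEWM} gave a deterministic scheme with $O(f^2\log^2n\log\log n)$ bits. Long, Pettie and Saranurak reduced this to $\tilde O(\sqrt f)$ bits~\cite{LPS25}, and recently to $O(\log^2n)$ bits for every $f$~\cite{LPS26}. The known lower bound is $\Omega(\log n)$, which holds because the edges of a path need distinct labels.

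The scheme of~\cite{LPS26} takes a cycle basis with $O(\log n)$ cycles through each edge and stores the names of these cycles. A better basis cannot close the remaining gap. In a cubic graph of logarithmic girth, every cycle basis has $\Omega(\log n)$ cycles through an average edge.

\subsection{Our Result}

We close the gap up to a power of $\log\log n$. Throughout, $\tilde O$ hides powers of $\log n$.

\begin{theorem}\label{thm:main}
There is a deterministic decoder with the following property. Every $n$-vertex graph has labels of $O(\log n)$ bits per vertex and $O(\log n\,(\log\log n)^9)$ bits per edge from which the decoder correctly answers every query $(s,t,F)$, with no bound on $|F|$, in $\tilde O(|F|)$ time. For every constant $c$, a randomized algorithm with expected polynomial running time outputs such labels with probability at least $1-n^{-c}$.
\end{theorem}

The failure probability concerns the construction only. Once it succeeds, all queries are answered correctly. Correct labels can also be found deterministically by exhaustive search, but we do not know how to find them in deterministic polynomial time. When that is required, our decoder still improves on~\cite{LPS26}.

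\begin{theorem}\label{thm:det}
Labels of $O(\log^2n)$ bits that answer every query in $\tilde O(|F|)$ time can be computed in deterministic polynomial time.
\end{theorem}

Table~\ref{tab} compares the bounds. In both theorems the decoder processes $F$ once, after which each pair $s,t$ costs two binary searches.

\begin{table}[ht]
\centering
\caption{Schemes for general graphs. All constructions take polynomial time.}\label{tab}
\begin{tabular}{rcccc}
 & label size & query time & construction & support\\\hline
\cite{DP21} & $O(f+\log n)$ & $\tilde O(f^3)$ & rand. & whp\\
\cite{DP21} & $O(\log^3n)$ & $\tilde O(|F|)$ & rand. & whp\\
\cite{DP21} & $O(f\log n)$ & $\tilde O(f^3)$ & rand. & full\\
\cite{IEWM} & $O(f^2\log^2n\log\log n)$ & $\tilde O(|F|^4)$ & det. & full\\
\cite{LPS25} & $\tilde O(\sqrt f)$ & $\mathrm{poly}(f\log n)$ & det. & full\\
\cite{LPS26} & $O(\log^2n)$ & $O(|F|^3\log n)$ & det. & full\\
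Theorem~\ref{thm:det} & $O(\log^2n)$ & $\tilde O(|F|)$ & det. & full\\
Theorem~\ref{thm:main} & $O(\log n\,(\log\log n)^9)$ & $\tilde O(|F|)$ & rand. & full\\\hline
\end{tabular}
\end{table}

\subsection{Related Work}

Labeling under faults was introduced by Courcelle and Twigg~\cite{CT07} for restricted graph classes. Testing cuts through the cycle space is due to Pritchard and Thurimella~\cite{PT11} and was brought to labeling in~\cite{DP21}. Cycle bases of congestion $O(\log^2n)$ are due to Freedman and Hastings~\cite{FH21}. Knauer~\cite{Kna26} proved the bound $O(\log n)$, and~\cite{LPS26} made it deterministic. For whp support,~\cite{LPS25} obtained $O(\log^2n\log f)$ bits.

Several of our tools come from network routing. We use well-linked decompositions~\cite{CKS05}, Chuzhoy's routing theorem~\cite{Chu16} and the Bene\v{s} network~\cite{Ben65}. Splitting a highly connected graph at random follows Rao and Zhou~\cite{RZ10}. Reaching high connectivity through well-linked clusters follows Andrews~\cite{And10}. Our hierarchy adapts the local search of~\cite{RST14,LPS25}. The analysis of Lemma~\ref{lem:thin} combines a first-moment count like Gallager's~\cite{Gal63} with the local lemma over connected sets, as used by Bilu and Linial~\cite{BL06}.

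\subsection{Roadmap}

Section~\ref{sec:not} fixes notation. Section~\ref{sec:frame} reduces labeling to the construction of \emph{linkers} and derives Theorem~\ref{thm:det}. Section~\ref{sec:outline} states the main lemmas, and Section~\ref{sec:wrap} derives Theorem~\ref{thm:main} from them. The lemmas are proved in Section~\ref{sec:details}. Section~\ref{sec:concl} lists what remains open.

\section{Notations and Terminologies}\label{sec:not}

The input graph is simple. Auxiliary graphs may have loops and parallel edges. Every edge has two \emph{ends}, each located at a vertex. We write $\partial S$ for the set of edges leaving a vertex set $S$. A \emph{cut} is a set of this form, possibly empty. An edge set is a cut if and only if it meets every cycle evenly. It suffices to test a generating set of the binary cycle space.

An \emph{embedding} of $H$ in $G$ maps vertices to vertices, not necessarily injectively, and each edge to a walk between the images of its endpoints. Its \emph{congestion} is the largest total number of traversals of an edge of $G$. The \emph{pullback} of $F\subseteq E_G$ consists of the edges of $H$ whose walks traverse $F$ an odd number of times. We say that $F$ is a \emph{cut on $H$} if its pullback is a cut of $H$. Embeddings and pullbacks compose.

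\emph{Terminals} are objects located at vertices, possibly several at one vertex. Let $a(S)$ count the terminals in $S$. The terminals are \emph{$\alpha$-well-linked}, where $\alpha\le1$, if $|\partial S|\ge\alpha\min\{a(S),a(V\setminus S)\}$ for all $S$.

The construction is recursive, and $N$ bounds the size of the current instance. We assume that $N$ exceeds a large constant. All auxiliary graphs and walks have size $N^{O(1)}$. We put $\lambda=\log\log N$ and write $\plog$ for a quantity bounded by a fixed power of $\log N$. A \emph{word} has $O(\log N)$ bits. To \emph{construct} an object means to output it, for any given $\varepsilon>0$, with probability at least $1-\varepsilon$ in expected time $\mathrm{poly}(N,1/\varepsilon)$.

\section{Construction Framework}\label{sec:frame}

\subsection{Linkers}

\begin{definition}
A \emph{linker} of $G$ consists of edge labels and a deterministic decoder that does not depend on $G$. From the labels of any $F\subseteq E_G$, the decoder partitions the ends of $F$ into classes, each lying in one component of $G-F$.

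A set $F'$ is \emph{admitted} if there are $F\supseteq F'$ and a coloring of the ends of $F$ by $\pm1$, constant on each class, whose bichromatic edges are exactly $F'$. The linker is \emph{exact} if it admits only cuts.
\end{definition}

\begin{lemma}\label{lem:frame}
An exact linker of $b$ bits for an $n$-vertex graph gives labels of $O(\log n)$ bits per vertex and $b+O(\log n)$ bits per edge that answer all queries. A query takes one call to the linker and $\tilde O(|F|)$ further time.
\end{lemma}

\subsection{Transformation of Linkers}

We use the following operations throughout.

\begin{lemma}\label{lem:ops}
\begin{enumerate}
\item[(a)] Linkers of $G$ with $b_1$ and $b_2$ bits can be joined into one with $b_1+b_2+O(\log N)$ bits that admits only sets admitted by both.
\item[(b)] Let $H_1,H_2,\dots$ have linkers of at most $b$ bits, and embed their disjoint union in $G$ with congestion $c$. Then $G$ has a linker of $c\,(b+O(\log N))$ bits whose admitted sets pull back to admitted sets of every $H_i$.
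\item[(c)] A family of closed walks with congestion $c$ gives a linker of $O(c)$ words whose admitted sets are traversed evenly by each of the walks.
\end{enumerate}
\end{lemma}

Apart from calling the given decoders, these decoders only sort their input and compute connected components. Theorem~\ref{thm:det} follows by applying part (c) and Lemma~\ref{lem:frame} to a cycle basis of congestion $O(\log n)$. Such a basis is computed in deterministic polynomial time in~\cite{LPS26}.

Let $T$ be a spanning tree of a connected graph and $X$ a set of non-tree edges. A linker \emph{checks} $T+X$ if every admitted set meets every cycle of $T+X$ evenly. The \emph{chord diagram} $K$ of $(T,X)$ has the ends of $X$ as its vertices. They are joined into a path in the order in which an Euler tour of $T$ first reaches them, and the edges of $X$ are added as chords. Following the tour embeds $K$ with congestion at most $2$. A chord and the subpath between its ends map, modulo $2$, to a fundamental cycle. Hence a cut on $K$ meets every cycle of $T+X$ evenly.

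\section{Technical Outline of Our Approach}\label{sec:outline}

\subsection{First Technique: Thinning by Long Walks}

A basis cycle tests one parity. A long walk on which every edge stores its position does more, because it links every two faults that are consecutive on it. We show that $\lambda^{O(1)}$ random walks per edge leave only a $1/\plog$ fraction of the parities to be tested by other means.

\begin{lemma}\label{lem:thin}
Let the path of a chord diagram $K$ be divided into subpaths, called \emph{blocks}, of at most $\plog$ vertices. Designate one \emph{center} in each block. One can construct
\begin{itemize}
\item a graph $\Theta$ on the centers, of maximum degree $O(\lambda^3)$, embedded in $K$ with congestion $O(\lambda^4)$, and
\item a linker of $K$ with $O(\lambda^4)$ words,
\end{itemize}
such that every admitted set that is a cut on $\Theta$ is a cut of $K$.
\end{lemma}

The proof is a compression argument. An admitted set puts signs on the walks. Its deviation from a cut is determined by a few bits at each vertex where these signs split unevenly among the incident edges. Uneven splits are so unlikely that no such description can occur.

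\subsection{Second Technique: Testing the Thin Graph}

It remains to test $\Theta$. In a well-linked graph, sufficiently sparse centers leave room for a network that closes each edge of $\Theta$ into a cycle.

\begin{lemma}\label{lem:wl}
Let $U$ be a connected graph with a spanning tree $T$ and a set $X$ of non-tree edges. If the ends of $X$ are $1/\plog$-well-linked in $U$, one can construct a linker of $U$ with $O(\lambda^4)$ words that checks $T+X$.
\end{lemma}

A general graph has $\Theta(\log N)$ levels of well-linked sets, and an edge cannot afford to serve them all. In a highly connected graph, two levels per edge suffice. We state this in a form that also splits the vertices of high degree.

\begin{lemma}\label{lem:high}
There is $r_0=O(\log^3N)$ with the following property. Let $Q$ be an $r_0$-edge-connected graph with at most $N$ vertices and maximum degree $\plog$. For each vertex $v$, fix a path $P_v$ whose vertices are the ends at $v$. One can construct a graph $H$ on the ends of $Q$, and an exact linker of $H$ with $O(\lambda^4)$ words. The graph $H$ has maximum degree at most $7$. It consists of the edges of $Q$, the paths $P_v$, and further edges that join ends at a common vertex.
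\end{lemma}

The input has low degree, so we simulate the vertices of $Q$ by well-linked sets. Only a small cut can obstruct this.

\begin{lemma}\label{lem:wide}
There is $\Lambda=\plog$ with the following property. Let $G$ be connected, with at most $N$ vertices and maximum degree at most $3$. Let $T$ be a spanning tree and $X$ a set of non-tree edges. One can construct either
\begin{itemize}
\item a \emph{weak cut}: a cut $\partial S$ with $|\partial S|\le\Lambda$ and more than $3|\partial S|$ ends of $X$ on each side, or
\item a linker of $G$ with $O(\lambda^8)$ words that checks $T+X$.
\end{itemize}
\end{lemma}

\section{Wrap-Up}\label{sec:wrap}

We handle weak cuts by a recursion in which each edge enters two subproblems, whose words are about half as long.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replace each vertex of degree above $3$ by a path of edges that never fail. By Lemma~\ref{lem:frame}, it suffices to construct exact linkers for graphs $G$ of maximum degree at most $3$ with at most $N=O(n^2)$ vertices. Let $b(N)$ be the number of bits we use. For constant $N$, Lemma~\ref{lem:ops}(c) gives $b(N)=O(1)$. Otherwise put $M=\lceil\sqrt{2\Lambda N}\rceil$.

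We maintain a partition of $G$ into connected \emph{parts}, initially its components. Each part is divided into connected \emph{cells} of at most $M$ vertices, initially singletons. In each part, take a spanning tree $T$ that contains a spanning tree of every cell. Let $X$ be the non-tree edges between cells of the part, and apply Lemma~\ref{lem:wide} to the part. If it returns a weak cut, we do one of the following and try again.
\begin{enumerate}
\item If one side $S$ has at most $M$ vertices, remove $S$ from all cells, make it a cell, and split the cells into components. At least $(a(S)-|\partial S|)/2>|\partial S|$ edges of $X$ lie inside $S$, so the number of edges between cells decreases.
\item If both sides have more than $M$ vertices, replace the part by the components of the two sides, and reset their cells to singletons.
\end{enumerate}
Step 2 decreases $\sum_P\max\{0,|P|/M-1\}$, summed over the parts, by at least $1$. It therefore occurs at most $N/M$ times, and the process ends after polynomially many steps. The set $Y$ of edges between parts then satisfies $2|Y|\le2\Lambda N/M\le M$.

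Let $G_Y$ be the union of $Y$ and all the trees $T$. The cycle space of $G$ is generated by the cycles of the cells, of the graphs $T+X$, and of $G_Y$. Indeed, every non-tree edge inside a part has its fundamental cycle in a cell or in $T+X$.

The cycle space of $G_Y$ has dimension at most $|Y|$. Repeatedly delete its vertices of degree at most $1$. Then suppress those of degree $2$, keeping a loop for each cycle component. The result has at most $2|Y|\le M$ vertices and is embedded in $G$ with congestion $1$. We recurse on this graph and on every cell. Lemma~\ref{lem:ops} gives an exact linker of $G$ with
\[
b(N)\le2\,b(M)+O(\lambda^8\log N).
\]
Since $2\log M=\log N+O(\lambda)$, this implies
\[
\frac{b(N)}{\log N}\le\Bigl(1+O\Bigl(\frac{\lambda}{\log N}\Bigr)\Bigr)\frac{b(M)}{\log M}+O(\lambda^8).
\]
The values of $\log N$ decrease geometrically along the recursion. So there are $O(\lambda)$ levels, and the product of the factors is bounded. Hence $b(N)=O(\lambda^9\log N)$.

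The total size of the instances at most doubles from one level to the next. There are thus polynomially many calls, and we run each with a sufficiently small $\varepsilon=n^{-O(1)}$. The final decoder nests the decoders of Lemmas~\ref{lem:ops} and~\ref{lem:thin} to depth $O(\log\log n)$. Each of them sorts its input and computes connected components, so the query time is $\tilde O(|F|)$.
\end{proof}

\section{Technical Details}\label{sec:details}

\subsection{Known Tools}

We use the polynomial-time $O(\log N)$-approximation for sparsest cut with terminals~\cite{LR99}. Given $\beta$, it either finds a set with $|\partial S|<\beta\min\{a(S),a(V\setminus S)\}$ or certifies $\Omega(\beta/\log N)$-well-linkedness.

Statements like the next one are known from the work of Chuzhoy~\cite{Chu16}. Appendix~\ref{app} derives this exact form from her main theorem.

\begin{proposition}\label{prop:route}
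Let a connected graph have $1/\plog$-well-linked terminals. There is $g=\plog$ such that, given disjoint sets of at least $g$ terminals each, one can choose a representative of each set so that every matching on the representatives can be embedded with congestion $O(\lambda)$. The choice and the embeddings take expected polynomial time.
\end{proposition}

By edge coloring, every graph of maximum degree $d$ on the representatives embeds with congestion $O(d\lambda)$.

\begin{proposition}[\cite{MT10} and {\cite[Theorem 2.2]{HSS11}}]\label{prop:lll}
Consider events $B$, each determined by a nonempty set $\mathrm{vbl}(B)$ of independent variables. Let $\eta\le1/2$ and $\omega(B)=\Pr[B]\,e^{2\eta|\mathrm{vbl}(B)|}$. Suppose that $\sum_{B:\,w\in\mathrm{vbl}(B)}\omega(B)\le\eta$ for every variable $w$. Then the Moser--Tardos algorithm avoids any chosen subfamily of the events, and its expected number of resamplings is at most the number of variables. Every other event $B$ holds at the end with probability at most $\omega(B)$.
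\end{proposition}

This is the usual statement, with its hypothesis verified by $1-\omega\ge e^{-2\omega}$.

\subsection{Proofs of Lemmas~\ref{lem:frame} and~\ref{lem:ops}}

\begin{proof}[Proof of Lemma~\ref{lem:frame}]
By storing component names we may assume that $G$ is connected. Fix an Euler tour of a spanning tree. A vertex stores its first position on the tour. An edge stores its linker label and the positions and directions of its traversals.

The traversals of $F$ split the tour into intervals. Form a graph on these intervals and the ends of $F$. Join each interval to the ends that bound it, and connect the ends within each class of the linker. Answer ``connected'' if the intervals of $s$ and $t$ lie in one component. This answer is always correct, since every join stands for a walk in $G-F$.

Otherwise color the component of $s$ by $+1$ and everything else by $-1$. The set $F'\subseteq F$ of bichromatic edges is admitted, so it is a cut. Along the tour, the color changes exactly at the traversals of $F'$. The tour thus crosses this cut an odd number of times between $s$ and $t$, so they are disconnected.
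\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ops}]
In all cases, $O(\log N)$ extra bits describe the format of the label.

(a) Concatenate the labels and output the finest common coarsening of the two partitions.

(b) For each traversal of $e\in E_G$ by the walk of an edge $e'$ of $H_i$, the edge $e$ stores $i$, the name and label of $e'$, and the index and direction of the traversal. Given $F$, let $F_i$ be the edges of $H_i$ whose walks meet $F$. Along each such walk, merge the exit end of each traversal of $F$ with the entry end of the next. Let the first entry end and the last exit end represent the two ends of $e'$. Run the decoder of $H_i$ on $F_i$ and merge the representatives accordingly. All merges are valid, because walks in $H_i-F_i$ map to walks in $G-F$.

A coloring that is constant on the resulting classes colors the ends of $F_i$ through their representatives. An edge of $F_i$ is bichromatic exactly when its walk has an odd number of bichromatic traversals. So the pullback is admitted.

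(c) Apply (b) to single loops, each with the linker that puts its two ends in one class.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:thin}}

\paragraph{Strands.}
Let $\mu=\plog$ bound the block size, and put $D=\lceil\log\mu\rceil+1$ and $\delta=1/(20D)$. On each block build a binary tree rooted at the center. The children of the root are the medians of the subpaths to its left and right, and so on recursively. The depth is at most $D$. Add these \emph{tree edges} to $K$ as new edges, obtaining a graph $K^+$ of maximum degree at most $6$. Embed each tree edge as the subpath between its endpoints. Tree edges of equal depth get edge-disjoint subpaths, so $K^+$ embeds in $K$ with congestion at most $D+1$.

Replace each edge of $K^+$ by $\tau$ arcs in each direction, where $\tau=O(\lambda^3)$ is fixed below. At every non-center $v$ we shall choose a bijection $\pi_v$ from the entering arcs to the leaving arcs. These bijections partition the arcs into walks, called \emph{strands}. An \emph{open} strand runs from a center to a center. A \emph{closed} strand avoids the centers.

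The graph $\Theta$ has one edge for each open strand and one for each subpath between consecutive centers. Its degree is $O(\tau)$ and its congestion is $O(\tau D)$, as required.

\paragraph{The linker.}
Regard the strands as walks in $K$. An edge stores the positions of its endpoints on the path, and whether it is a chord. For each traversal by a strand, it stores the name of the strand and the index and direction of the traversal. It also stores whether that strand is open and, if so, the position of its first vertex. This takes $O(\lambda^4)$ words.

Given $F$, the decoder splits the path into intervals at the failed path edges, and merges the ends that lie in a common interval. Along each strand it merges the exit end of each traversal of $F$ with the entry end of the next, cyclically if the strand is closed. For an open strand, it also merges the first entry end with the ends in the interval of the strand's first vertex.

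Let $F'\ne\emptyset$ be admitted through $F$, and suppose that it is a cut on $\Theta$. The coloring of the ends extends to $x:V_K\to\{\pm1\}$, constant on intervals. Along the path, $x$ changes exactly at $F'$. By the merging rules, each strand has a running color that changes exactly at $F'$ and agrees with $x$ at every traversal of $F$. An open strand starts with the color $x$ of its first vertex. A closed strand that avoids $F$ gets any constant color. Let $F^+$ be the pullback of $F'$ to $K^+$. We need two facts.
\begin{enumerate}
\item[(F1)] \emph{An open strand agrees with $x$ at both of its endpoints.} The graph $\Theta$ contains the subpaths between consecutive centers. So the sides of the cut on $\Theta$ are the color classes of $x$, which determines the parity of each open strand.
\item[(F2)] \emph{If $e\in F^+$, then at each endpoint of $e$ all $2\tau$ arcs of $e$ have the same color.} The image of $e$ contains an edge of $F'$, where all these arcs agree with $x$.
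\end{enumerate}

\paragraph{Patterns.}
From now on we regard strands as walks in $K^+$. A \emph{pattern} is a map $\sigma:E_{K^+}\to\{\pm1\}$ that equals $1$ on tree edges. A \emph{$\sigma$-signing} of a strand gives a sign to each of its visits to a vertex. Crossing $e$ must multiply the sign by $\sigma(e)$, and visits to centers must have sign $+1$.

Given signings of the strands through $v$, let $h(v)$ be the average sign at $v$. For an incident edge $e$, let $\Out(v,e)$ and $\In(v,e)$ be the average signs at $v$ of the $\tau$ arcs leaving and entering along $e$.

The set $F'$ defines a pattern as follows. Let $\chi:V_K\to\{\pm1\}$ agree with $x$ on the centers and change along a tree edge exactly when that edge is in $F^+$. For $e=uv$, put $\sigma(e)=\chi(u)\chi(v)$ if $e\notin F^+$, and $\sigma(e)=-\chi(u)\chi(v)$ otherwise. If $\sigma\equiv1$, then $F'$ is a cut of $K$. By (F1), multiplying the running colors by $\chi$ gives a $\sigma$-signing of every strand.

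For these signings, call $v$ \emph{rough} if some $\Out(v,e)$ or $\In(v,e)$ differs from $h(v)$ by more than $\delta$. Otherwise call it \emph{smooth}. Centers are smooth and have $h=1$. For $e=uv$ we have $\In(v,e)=\sigma(e)\Out(u,e)$. Together with (F2), this gives
\begin{align}
|h(v)-\sigma(e)h(u)|&\le2\delta &&\text{if $u$ and $v$ are smooth},\label{eq:grad}\\
|h(u)|&\ge1-\delta &&\text{if $u$ is smooth and $e\in F^+$}.\label{eq:pure}
\end{align}

\paragraph{A short description of the pattern.}
Call $v$ \emph{mixed} if $|h(v)|\le1/2$. The \emph{record} of $v$ has nine bits: whether $v$ is mixed, the sign of $h(v)$ (positive if $h(v)=0$), the value $\chi(v)$, and the values of $\sigma$ on the edges at $v$.

Any set $Z$ of non-centers with arbitrary records defines a pattern $\sigma_Z$. Consider an edge $uv$ of $K$. If it has an endpoint in $Z$, use the value recorded at the first such endpoint in path order. Otherwise let $u'$ be the nearest ancestor of $u$, possibly $u$ itself, that is a center or lies in $Z$, and define $v'$ likewise. Centers count as positive and not mixed. Put
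\[
\sigma_Z(uv)=\begin{cases}\chi(u')\chi(v')&\text{if $u'$ and $v'$ are both mixed},\\ \operatorname{sign}h(u')\cdot\operatorname{sign}h(v')&\text{otherwise},\end{cases}
\]
reading all values from the records. Note that $\sigma_Z(uv)$ depends only on the members of $Z$ in the blocks of $u$ and $v$, and on their records.

Let $Z^*$ consist of the rough vertices and their children, with their true records. We claim that
\begin{equation}\label{eq:desc}
\sigma=\sigma_{Z^*}.
\end{equation}
Take an edge $uv$ of $K$ with $u,v\notin Z^*$. Every vertex on the tree path from $u'$ to $u$ is smooth, because it or its child on the path lies outside $Z^*$. By~\eqref{eq:grad}, $h$ varies by at most $2\delta D=1/10$ on this path. The same holds from $v'$ to $v$.

If $u'$ and $v'$ are both mixed, then $|h|\le0.6$ on both paths. By~\eqref{eq:pure}, no edge of $F^+$ touches them. Hence $\chi$ is constant on each path, and $\sigma(uv)=\chi(u')\chi(v')$. Otherwise one of $|h(u')|,|h(v')|$ exceeds $1/2$, while
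\[
|h(v')-\sigma(uv)h(u')|\le2\delta(2D+1)<1/2.
\]
Then $\sigma(uv)$ is the product of the two signs. This proves~\eqref{eq:desc}.

Since $\sigma_\emptyset\equiv1$, it remains to choose the bijections so that $Z^*$ is always empty.

\paragraph{Long strands.}
Choose the $\pi_v$ independently and uniformly. Put $J=6^D\lceil\log^2N\rceil$ and $L=6\mu\tau J$. Follow a strand from a fixed arc until it ends or closes up, exposing the bijections as they are needed. When it first enters a block, no bijection there has been exposed. With probability at least $6^{-D}$ it then climbs the tree and stops without leaving the block. So it visits more than $J$ blocks with probability at most $e^{-\log^2N}$.

Call this a \emph{long event}. At most $6\mu\tau$ arcs have their heads in one block, so a long event is decided by reading at most $L$ bijections. If no long event occurs, every strand has at most $L$ arcs.

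\paragraph{Witnesses.}
Define a graph $\Pi$ on $V_K$. Two vertices are adjacent if their blocks coincide or are joined by a piece of a strand with at most $L$ arcs. Its maximum degree is at most $\Delta=13\mu^2\tau L$.

A \emph{witness} of size $k\ge1$ consists of a set $Z$ of $k$ non-centers with records, a subset $Z_0\subseteq Z$ with $|Z_0|\ge k/6$, and a direction $\mathrm{dir}\in\{\Out,\In\}$. It also specifies an incident edge $e_z$ and a sign $\epsilon_z$ for each $z\in Z_0$. Each set $Z$ carries at most $2(13\cdot2^9)^k\le2^{14k}$ witnesses. A witness \emph{occurs} if
\begin{enumerate}
\item[(W1)] $Z$ is connected in $\Pi$,
\item[(W2)] every strand through $Z_0$ has at most $L$ arcs, and
\item[(W3)] the strands through $Z_0$ have $\sigma_Z$-signings with
$\sum_{z\in Z_0}\epsilon_z\bigl(\mathrm{dir}(z,e_z)-h(z)\bigr)\ge\delta|Z_0|$.
\end{enumerate}

Suppose that no long event occurs and that some $F'$ has $Z^*\ne\emptyset$. Let $Z$ be a component of $\Pi[Z^*]$. If a strand through $Z$ visits a block, then all members of $Z^*$ in that block lie in $Z$. By~\eqref{eq:desc}, $\sigma_Z=\sigma$ along every such strand. At least a third of $Z$ is rough, and at least half of these vertices are rough in the same direction. Taking them as $Z_0$ gives a witness that occurs. It therefore suffices to avoid all long events and all witnesses.

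\paragraph{The probability of a witness.}
Fix a witness and all bijections outside $Z_0$. We show that
\begin{equation}\label{eq:prob}
\Pr[\text{(W3)}]\le q^{|Z_0|},\qquad\text{where } q=(6\tau+1)e^{-\delta^2\tau/2}.
\end{equation}
Reversing all arcs if necessary, assume $\mathrm{dir}=\Out$. Let $\xi$ assign a sign, at its tail, to each arc leaving a vertex of $Z_0$. It determines the sum in (W3). It also determines the sign of each arc entering a vertex of $Z_0$. To find that sign, trace the arc back to $Z_0$ or to a center, and multiply by $\sigma_Z$ along the way.

Suppose $\xi$ makes $p_z$ of the $n_z\le6\tau$ arcs leaving $z$ positive. If $\xi$ comes from signings, each $\pi_z$ must preserve signs. This has probability at most $\prod_z\binom{n_z}{p_z}^{-1}$. We sum over the $\xi$ that satisfy the inequality in (W3), and bound the indicator of that inequality by an exponential. For $\theta>0$,
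\[
\Pr[\text{(W3)}]\le\prod_{z\in Z_0}\Bigl(e^{-\theta\delta}\sum_{p=0}^{n_z}\mathbb E_p\,e^{\theta\epsilon_z(\Out(z,e_z)-h(z))}\Bigr),
\]
where $\mathbb E_p$ averages over all placements of $p$ positive signs on the arcs leaving $z$. Here $\Out(z,e_z)$ is the mean of $\tau$ signs sampled without replacement from a population with mean $h(z)$. By Hoeffding's bound~\cite{Hoe63}, each expectation is at most $e^{\theta^2/(2\tau)}$. Taking $\theta=\delta\tau$ proves~\eqref{eq:prob}.

We have $\delta=\Omega(1/\lambda)$ and $\log\Delta=O(\lambda+\log\tau)$. So we can fix $\tau=O(\lambda^3)$ with $q\le\Delta^{-36}$.

\paragraph{Avoiding all witnesses.}
To decide whether a witness occurs, follow every strand for up to $L$ arcs forward and backward from the blocks of $Z$. This reads $\pi_w$ only if $w$ lies in $Z$ or is adjacent to $Z$ in $\Pi$, so it reads at most $k(\Delta+1)$ bijections. Split the event into disjoint events $B$, one for each accepting sequence of values read. Split the long events in the same way. We verify the hypothesis of Proposition~\ref{prop:lll} with $\eta=1/(2\Delta+2)$. A witness event then has $\omega(B)\le e^k\Pr[B]$.

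If such a $B$ occurs and reads $\pi_w$, then $Z\cup\{w\}$ is connected in $\Pi$ and (W3) holds. The connectivity of $Z\cup\{w\}$ does not depend on the bijections at $Z_0$. Indeed, a piece of a strand that passes through $Z_0$ can be split at these visits into shorter connecting pieces. So~\eqref{eq:prob} applies conditionally on this connectivity. Moreover, $\Pi$ always has at most $2(e\Delta)^{k+1}$ sets $Z$ of size $k$ for which $Z\cup\{w\}$ is connected. Thus the witnesses of size $k$ contribute to the sum at $w$ at most
\[
e^k\,2^{14k}\,q^{k/6}\sum_{|Z|=k}\Pr[Z\cup\{w\}\text{ is connected}]
\le e^k\,2^{14k}\,\Delta^{-6k}\cdot2(e\Delta)^{k+1}\le\Delta^{-3k},
\]
since $\Delta\ge2^{20}$ for large $N$. The long events contribute at most $N^{O(1)}e^{-\log^2N}$. The total is at most $\eta$.

Run the Moser--Tardos algorithm on the long events and the witnesses of size at most $k_0=\lceil\log_\Delta(|V_K|/\varepsilon)\rceil$. To find one that occurs, enumerate the $|V_K|\Delta^{O(k_0)}$ witnesses on connected sets. Condition (W3) is easy to test, since each strand has at most two signings and the sum is additive over strands. The expected time is $\mathrm{poly}(N,1/\varepsilon)$. A larger witness occurs at the end with probability at most $|V_K|\sum_{k>k_0}\Delta^{-3k}\le\varepsilon$. \qed

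\subsection{Proof of Lemma~\ref{lem:wl}}

Let $K$ be the chord diagram of $(T,X)$. Its vertices are the terminals. Take $g$ from Proposition~\ref{prop:route}, and put $R=cg\lceil\log N\rceil$ for a large constant $c$. Divide the path into $k$ blocks of between $R$ and $2R$ terminals, or use one block if there are fewer than $R$. Put $j=\lceil\log k\rceil$.

Define a graph $B$ with vertices $(w,i)$, where $w$ is a binary string of length at most $j$ and $0\le i<2^{j-|w|}$. For each $w$, join the vertices $(w,i)$ into a path in the order of $i$. If $|w|<j$, also join $(w,i)$ to $(w0,\lfloor i/2\rfloor)$ and $(w1,\lfloor i/2\rfloor)$. The path of the empty string is the \emph{root path}. The graph $B$ has $O(k\log N)$ vertices and maximum degree at most $6$. It has two further properties.

First, $B$ grows from the root path by attaching planar strips, each between an existing path and a new path. The triangles and quadrilaterals of these strips generate its cycle space, and they have congestion $O(1)$.

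Second, directed demands on the root path with in- and out-degree at most $1$ can be routed in $B$ with congestion $O(1)$. This is Bene\v{s}'s argument. After identifying $2i$ with $2i+1$, the in- and out-degrees are at most $2$. Bipartite edge coloring splits the demands into two sets with in- and out-degree at most $1$. Move the endpoints of one set to path $0$ and those of the other to path $1$, and recurse.

If $k=1$, then $B$ is a single vertex, which we place at an arbitrary center. Otherwise split each block into $c\lceil\log N\rceil$ sets of at least $g$ terminals and apply Proposition~\ref{prop:route}. Choose one representative in each block as its center. Place the first $k$ vertices of the root path at the centers, and the other vertices of $B$ at distinct other representatives. This embeds $B$ in $U$ with congestion $O(\lambda)$.

Apply Lemma~\ref{lem:thin} to obtain $\Theta$. Its non-loop edges split into $O(\lambda^3)$ matchings. Close each such edge by its route in $B$. These closed walks, the loops of $\Theta$, and the faces of the strips generate the cycle space of $B\cup\Theta$. Their congestion in $U$ is $O(\lambda^4)$. By Lemma~\ref{lem:ops}(c), they give a linker whose admitted sets are cuts on $\Theta$. Join it with the linker of Lemma~\ref{lem:thin}, transferred to $U$. Every admitted set is then a cut on $K$. \qed

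\subsection{Proof of Lemma~\ref{lem:high}}

\paragraph{A hierarchy of highly connected clusters.}
A vertex set is \emph{$\rho$-strong} if every partition of it into $k$ parts has at least $\rho(k-1)$ crossing edges. This can be tested, and a violating partition found, in polynomial time~\cite{Cun85}. Let $\ell=\lceil\log N\rceil$ and $\rho_i=c\,\ell^2(\ell+1-i)$ for a large integer constant $c$. Put $r_0=2\rho_0$, so that $V_Q$ is $\rho_0$-strong. This is the cluster of depth $0$.

Let $C$ be a $\rho_i$-strong cluster of depth $i$ with $|C|\ge2$, and work inside $Q[C]$. We partition $C$ into $\rho_{i+1}$-strong \emph{children} of size at most $|C|/2$, so that the ends of the set $X_C$ of crossing edges are $1/\plog$-well-linked. Start with singletons and repeatedly decrease the integer
\[
\Phi=|X_C|-\rho_{i+1}\cdot(\text{number of parts}).
\]
If a part is not $\rho_{i+1}$-strong, refining it decreases $\Phi$.

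Now take $S\subseteq C$ with $|S|\le|C|/2$. Suppose it contains $m$ edges of $X_C$ and $k$ whole parts. Removing $S$ from all parts and making it a part changes $\Phi$ by at most $|\partial S|-m+\rho_{i+1}k$. Applying the strength of $C$ to these $k$ parts and the remainder gives $\rho_ik\le m+|\partial S|$. So if the move does not decrease $\Phi$, then
\[
m\le|\partial S|+\frac{\rho_{i+1}}{\rho_i}\,(m+|\partial S|),\qquad\text{and hence}\qquad m\le2(\ell+1)|\partial S|.
\]
In that case $S$ contains at most $(4\ell+5)|\partial S|$ ends of $X_C$. The sparsest cut algorithm therefore either yields a move that decreases $\Phi$ or certifies the desired well-linkedness. We recurse on the children. Clusters with at least two vertices have depth less than $\ell$.

\paragraph{Two levels per edge.}
Give each edge an independent uniform color in $\{0,\dots,\ell-1\}$. Every cluster is $c\ell^2$-edge-connected. By Karger's sampling theorem~\cite{Kar99}, with high probability each color gets at least a $1/(2\ell)$ fraction of every cut of every cluster.

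For $C$ of depth $i$, let $U_C$ consist of $X_C$ and the non-loop edges of color $i$ inside the children. Then $U_C$ is connected, it is connected inside each child, and the ends of $X_C$ are $1/\plog$-well-linked in it. These properties can be certified in polynomial time, so we repeat the coloring until they hold. Each edge lies in at most two graphs $U_C$.

Choose a spanning tree $T_C$ of $U_C$ that contains a spanning tree of each child. By induction on the hierarchy, the cycles of the graphs $T_C+X_C$ and the loops generate the cycle space of $Q$.

\paragraph{Splitting the vertices.}
Obtain $\tilde U_C$ from $U_C$ by replacing each vertex with a new path through its ends in $U_C$. Let $H$ be the union of the edges of $Q$, the paths $P_v$, and all these new paths. Its maximum degree is at most $1+2+4=7$.

This replacement loses a factor of at most $2d$ in well-linkedness, where $d$ is the maximum degree of $Q$. To see this, take a cut that contains $j$ path edges, and move every split path to one side. The size of the cut and the terminal counts change by at most $dj$.

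Apply Lemma~\ref{lem:wl} to $\tilde U_C$, with the spanning tree formed by $T_C$ and the new paths, and with the non-tree edges $X_C\setminus T_C$. Apply it also to all non-tree edges of each graph $H_v$, the subgraph of $H$ induced by the ends at $v$. This is possible because $H_v$ is connected and has $\plog$ edges.

Contracting the graphs $H_v$ gives $Q$ without its loops. So the cycles we have checked generate the cycle space of $H$. Each edge takes part in at most two applications, and Lemma~\ref{lem:ops}(b) completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:wide}}

The terminals are the ends of $X$. Put $\beta=1/(100\log(6N))$. Let $\alpha=\Omega(\beta/\log N)$ be the well-linkedness that the sparsest cut algorithm certifies at threshold $\beta$. Take $g$ from Proposition~\ref{prop:route} for this $\alpha$, and put
\[
r=2r_0,\qquad\Lambda=rg,\qquad R=\lceil150g/\alpha\rceil.
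\]
If $a(V)\le4\Lambda+R$, then Lemma~\ref{lem:wl} applies directly, since $G$ is connected. Otherwise divide the chord diagram $K$ of $(T,X)$ into blocks of between $R$ and $2R$ terminals, and choose arbitrary centers.

\paragraph{Clusters and ports.}
For a vertex set $C$, let the weight $w_C(v)$ count the terminals and the edges of $\partial C$ at $v\in C$. In this proof a \emph{cluster} is a set $C$ such that $w_C$ is $\alpha$-well-linked in $G[C]$ and $a(C)>\max\{3|\partial C|,\Lambda\}$. A cluster is connected, because each of its components has positive weight.

In a cluster, split the terminals into $\lfloor a(C)/g\rfloor\ge r$ sets of size at least $g$. Apply Proposition~\ref{prop:route} inside $G[C]$, and call the representatives \emph{ports}. The total weight $w_C(C)$ is at most $3g$ times the number of ports.

We grow a family of disjoint clusters until the centers can be joined to distinct ports by \emph{access paths} of congestion at most $3$. Suppose this is not yet possible. The max-flow min-cut theorem gives a set $S$ with more than $3|\partial S|+p$ centers, where $p$ is the number of ports in $S$. The Euler tour crosses $\partial S$ at most $2|\partial S|$ times. So all but $2|\partial S|$ of these centers have their whole block in $S$, and
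\begin{equation}\label{eq:many}
a(S)>R\,(|\partial S|+p).
\end{equation}

Let a cluster $C$ have $p_C$ ports in $S$ and $c_C$ inner edges in $\partial S$. One of $S\cap C$ and $C\setminus S$ has weight at most $c_C/\alpha$. In the second case $C$ has at most $p_C+c_C/\alpha$ ports. In both cases $w_C(S\cap C)\le(3g/\alpha)(p_C+c_C)$. By~\eqref{eq:many}, these weights sum to at most $a(S)/50$. Let $S'$ be $S$ minus all clusters. Then
\[
a(S')\ge0.98\,a(S)>0,\qquad|\partial S'|\le|\partial S|+a(S)/50\le a(S')/10.
\]

We now decompose $S'$. Whenever the sparsest cut algorithm finds, in a current piece $C$, a cut of $c<\beta w_1$ edges between sides of weights $w_1\le w_2$, split the piece. With $w=w_1+w_2$, the new pieces have weights $w_1+c\le w/\sqrt2$ and $w_2+c\le w$. So the sum of $w\log w$ over the pieces changes by at most
\[
2c\log w-w_1/2\le-48c\log(6N).
\]
This sum is nonnegative and starts at no more than $1.1\,a(S')\log(6N)$. Hence at most $1.1\,a(S')/48$ edges are cut, and the final pieces satisfy $\sum_C|\partial C|<a(S')/3$. Some final piece $C$ thus has $a(C)>3|\partial C|$. If $a(C)\le\Lambda$, then $\partial C$ is a weak cut and we return it. Otherwise $C$ is a new cluster. After at most $N$ rounds, the access paths exist.

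\paragraph{A highly connected graph.}
Divide the ports of each cluster into sets of between $r$ and $2r$ ports, called \emph{routers}. Double every edge of $G$. For each router add a new vertex, joined to each of its ports by two edges. The resulting graph is Eulerian.

Suppose a cut of size less than $r_0$ separates two routers. Let $S\subseteq V_G$ be the side of the first router. Let $p_1$ count its ports outside $S$, and let $p_2$ count the ports of the second router inside $S$. Then $|\partial S|+p_1+p_2<r/4$. Both sides contain more than $3r/4>3|\partial S|$ terminals, so $\partial S$ is a weak cut and we return it.

Otherwise we split off all vertices of $G$. In an Eulerian graph, the edges at a vertex can be paired and shortcut without decreasing the edge-connectivity between any two other vertices, and this takes polynomial time~\cite{Mad78,LY13}. We obtain an $r_0$-edge-connected graph on the routers, possibly a single vertex. Its edges are walks in $G$ between ports. They have congestion at most $2$ and at most two ends at each port.

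Apply Lemma~\ref{lem:thin} to $K$. Extend each edge of $\Theta$ by the access paths of its two centers, and add it to the graph on the routers. Call the result $Q$. Its edges are walks of congestion $O(\lambda^4)$, with $O(\lambda^3)$ ends at each port. In particular $Q$ has maximum degree $\plog$.

\paragraph{The linker.}
For each router $v$, let $P_v$ list its ends port by port. Apply Lemma~\ref{lem:high}, and embed the resulting graph $H$ in $G$ as follows. Each end goes to its port, and each edge of $Q$ goes to its walk. Any other edge between ends at the same port goes to a trivial walk. The remaining edges form, in each cluster, a graph of degree $O(\lambda^3)$ on the ports, which we embed by Proposition~\ref{prop:route}. The total congestion is $O(\lambda^4)$. Lemma~\ref{lem:ops}(b) gives a linker of $G$ with $O(\lambda^8)$ words whose admitted sets are cuts on $H$.

Let $F'$ be a cut on $H$. The ends at one port are connected by trivial walks, so they lie on the same side. Put a center on the side of its port if its access path traverses $F'$ evenly, and on the other side otherwise. This shows that $F'$ is a cut on $\Theta$. After joining the linker of Lemma~\ref{lem:thin}, every admitted set is a cut on $K$. Hence the linker checks $T+X$. \qed

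\section{Concluding Remarks}\label{sec:concl}

The optimal label size for connectivity under arbitrarily many edge faults is $\log n\cdot(\log\log n)^{O(1)}$. Our methods leave two questions open.
\begin{itemize}
\item Do $O(\log n)$ bits suffice? We have not optimized the exponent $9$, but both Lemma~\ref{lem:thin} and the recursion lose unbounded factors.
\item Can the labels of Theorem~\ref{thm:main} be computed in deterministic polynomial time? Only the algorithm of Lemma~\ref{lem:thin} can fail without noticing, since we cannot efficiently certify the absence of large witnesses.
\end{itemize}

\appendix
\section{Proof of Proposition~\ref{prop:route}}\label{app}

Chuzhoy's theorem~\cite[Theorem 1 and the remark after it, arXiv version]{Chu16} states the following. Suppose that $k$ demand pairs admit a fractional routing of total value $z$, with congestion $1$ and at most one unit per pair. Then a randomized polynomial-time algorithm routes, with high probability, $\Omega(z/\log^{O(1)}k)$ of the pairs integrally with congestion $14$.

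Every matching on $\alpha$-well-linked terminals has a fractional routing with congestion $O(\log N/\alpha)$~\cite{LR99}. So for some $P=\plog$, a $1/P$ fraction of any matching on our terminals can be routed with congestion $14$. We repeat the algorithm until it succeeds.

\paragraph{Embedding an expander.}
Let $A$ be the number of terminals. We may assume $A\ge g$, where $g$ is chosen below. Powers of constant-degree expanders give a value $d=P^{O(1)}$ and, for every $m$, a $d$-regular graph on $m$ vertices with second eigenvalue at most $d/(4P)$. Order the terminals along an Euler tour of a spanning tree, and form $m=\lfloor A/d\rfloor$ runs of $d$ consecutive terminals. Identify the runs with the vertices of this regular graph, and their terminals with its ends. Its edges form a matching on the terminals, and we route at least $md/(2P)$ of them.

By the standard expander decomposition, we can delete at most half of the routed edges so that every remaining component has conductance $1/\plog$. Some component has average degree at least $d/(2P)$. By the expander mixing lemma it has at least $m/(4P)$ vertices. Replace each of its vertices by a path through its ends, in tour order. The resulting graph $Y$ has maximum degree at most $3$ and edge expansion $1/\plog$. Its vertices are at least $A/\plog$ distinct terminals, and it is embedded with congestion at most $16$.

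\paragraph{Routing between leaders.}
Every matching on $V_Y$ has a fractional routing in $Y$ whose congestion and path lengths are at most some $\ell=\plog$~\cite{LR99}. Take $\ell\ge1/\alpha$. Cut a spanning tree of $Y$ into connected pieces of between $\ell$ and $4\ell$ vertices, and choose a \emph{leader} in each. Choose $g=\plog$, with $g\ge\ell$, large enough that there are at least $A/g$ pieces.

Given a matching on the leaders, spread each unit of demand over $\ell$ vertices in each of its two pieces, and route between these vertices. This fractional routing has congestion $O(1)$ and path length $O(\ell)$. Such a routing can be rounded to an integral one of congestion $O(\log\ell)=O(\lambda)$ in expected polynomial time~\cite{LLRS01,HS19}.

\paragraph{Choosing the representatives.}
There are at most $A/g$ given sets. Select $\ell$ terminals in each of them, and $\ell$ terminals in each of equally many pieces. By well-linkedness, a single-commodity flow of congestion $1/\alpha$ sends one unit from each of the former and delivers one unit to each of the latter. Scale it by $1/\ell$ and continue it inside the pieces to the leaders.

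Now every given set sends one unit, every leader receives at most one, and the congestion is $O(1)$. By integrality of flows, one terminal from each set can be joined to a distinct leader by paths of congestion $O(1)$. These terminals are the representatives. A matching on them is routed through their leaders with congestion $O(\lambda)$. \qed

\end{document}
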